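\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Df}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Almost semiconvexity]{Almost semiconvexity of solutions to the degenerate quadratic Hessian equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $2$-convex viscosity solutions to
$$\sigma_2(D^2u) = f$$
with $f$ bounded and nonnegative satisfy an interior one-sided $C^{1,\alpha}$ estimate, for every $\alpha<1$ and in every dimension. The range of exponents is optimal. It follows that entire solutions to $\sigma_2(D^2u)=0$ that grow like $|x|^d$ with $d<2$ are, up to a linear function, convex functions of one variable.
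\end{abstract}
\maketitle

\section{Introduction}
This paper concerns $2$-convex viscosity solutions to the possibly degenerate equation
\begin{equation}\label{Eq}
\sigma_2(D^2u)=f\geq 0.
\end{equation}
Much of the work on (\ref{Eq}) has assumed that $u$ is convex or semiconvex. We show that the equation itself forces almost as much:

\begin{thm}\label{Main}
Let $0<\alpha<1$ and $p=\frac{n}{2(1-\alpha)}$. Let $u$ be a $2$-convex viscosity solution to (\ref{Eq}) in $B_1\subset\R^n$, with $f$ continuous. If $x\pm h\in B_{1/2}$, then
$$u(x+h)+u(x-h)-2u(x)\geq -C(n,\alpha)\left(\inf_{U}\|u-U\|_{L^\infty(B_1)}+\|f\|_{L^p(B_1)}^{1/2}\right)|h|^{1+\alpha},$$
where the infimum is over all convex functions $U$.
\end{thm}

\noindent No lower bound or modulus of continuity for $f$ enters, and if $f$ is bounded then every $\alpha<1$ is allowed. The solution $|x_1|$ of $\sigma_2(D^2u)=0$ shows that there is no matching upper bound. The exponent $\alpha=1$ fails even for positive continuous $f$ (Remark \ref{Sharp}).

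The content of Theorem \ref{Main} lies in the homogeneous equation
\begin{equation}\label{Hom}
\sigma_2(D^2u)=0,
\end{equation}
which also governs the large solutions to $\sigma_2(D^2u)=1$. For (\ref{Hom}) we obtain a Bernstein theorem:

\begin{thm}\label{Bernstein}
Let $u$ be a $2$-convex viscosity solution to (\ref{Hom}) in $\R^n$. Assume that $|u-U|\leq C(1+|x|)^d$ for some $d<2$ and some convex function $U$ (for example $U=0$). Then $u$ is the sum of a linear function and a convex function of one variable.
\end{thm}

\noindent The solution $Q=x_1^2+x_2^2-x_3^2/2$ shows that $d=2$ is not allowed when $n\geq3$.

Interior Hessian estimates for $\sigma_2(D^2u)=1$ were proven by Warren-Yuan \cite{WY} for $n=3$ and by Shankar-Yuan \cite{SY2} for $n=4$. In all dimensions they were first obtained under convexity or semiconvexity hypotheses (\cite{GQ}, \cite{MSY}, \cite{SY1}). Mooney \cite{M} derived the convex case from the Pogorelov-type estimate of Chou-Wang \cite{CW}, by showing that a convex solution cannot be affine on a piece of a hyperplane. Li-Wu \cite{LW} recently removed all convexity hypotheses; see \cite{HLT} for another proof. Schauder, $W^{2,p}$ and $C^{1,\alpha}$ estimates followed (\cite{CZZ}, \cite{L1}, \cite{L2}, \cite{H}).

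All of these results require $f\geq c>0$, and their constants are necessarily not linear in the size of $u$. For degenerate $f$, the pure interior estimates that we know of stop at the gradient bound (\cite{T}, \cite{CW}, and \cite{H}, \cite{LMZ} for rough data). That bound is optimal because of $|x_1|$. Theorem \ref{Main} says that, at every order below two, the loss of regularity is entirely in the convex direction.

Our proof is by blow-up at the best exponent. Hyperplanes on which the solution is affine, which are the obstruction in \cite{M}, are here the source of rigidity. If the best exponent is less than two, we obtain a nonconvex entire solution to (\ref{Hom}) with subquadratic growth. We show that a blow-down of it is affine on a minimal hypersurface in the viscosity sense, then that it is affine on a hyperplane, and finally that it is convex, which is a contradiction. The tools are maximum principles for functions of several points. We borrow reflection from Ishii-Lions \cite{IL} (used for Hessian equations in \cite{H}), the concavity function from Korevaar \cite{K} and Alvarez-Lasry-Lions \cite{ALL}, and the comparison of two tangent planes from Andrews \cite{A}. Lemma \ref{Jacobi} is a finite difference relative of the Jacobi inequalities in \cite{WY} and \cite{SY2}.

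We do not reach the endpoint for constant $f$. It remains open whether solutions to $\sigma_2(D^2u)=1$ in $B_1$ satisfy $D^2u(0)\geq -C(n)\|u\|_{L^\infty(B_1)}I$.

\begin{rem}\label{Sharp}
Let $n\geq 3$, $t=\log(1/|x|)$ and $u=t^{1/3}Q+t^{-1/3}|x|^2$. Then
$$D^2u=t^{1/3}D^2Q+2t^{-1/3}I+O(t^{-2/3}),$$
so $\sigma_2(D^2u)\to 6(n-1)$ as $x\to0$. No $C^2$ function touches $u$ at $0$ from either side. Thus near $0$ the function $u$ solves (\ref{Eq}) with $f$ positive and continuous, and it is not semiconvex.
\end{rem}

Section \ref{Preliminaries} fixes notation and states the decay estimate behind both theorems. Section \ref{Segments} contains a maximum principle and three applications. In Section \ref{BlowUp} we show that blow-up limits are finite, and in Section \ref{MinimalSets} we find the hyperplane. The theorems are proven in Sections \ref{ProofMain} and \ref{ProofBernstein}.

\section{Preliminaries}\label{Preliminaries}
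When $n=2$ all $2$-convex functions are convex, so until Section \ref{ProofBernstein} we assume $n\geq3$. We set $m=n-1$. For a symmetric matrix $M$ we write $M[\xi]=M\xi\cdot\xi$, $|M|^2=M:M$, and $\tr_\Pi M$ for the trace on a subspace $\Pi$. The projection onto $e^\perp$ is $P_e$. We often take traces by averaging over Gaussian vectors, and $\E$ denotes this average.

We begin with the operator. Let
$$\Gamma=\{M:\tr M\geq|M|\}=\{\sigma_1\geq0,\ \sigma_2\geq 0\}.$$
If $M\in\Gamma$ and $|S|\leq1$, then $(I-S):M\geq0$. In particular $\tr_\Pi M\geq0$ for every hyperplane $\Pi$. Given $A\in\Gamma$ with $\sigma_2(A)=\eps^2>0$, let $\lambda$ be its largest eigenvalue, let $\nu$ be a unit eigenvector for $\lambda$, and put
$$a=\frac1m\left(I-\frac{A}{\tr A}\right),\qquad A'=P_\nu AP_\nu,\qquad N^2=a:A^2.$$

\begin{lem}\label{Algebra}
With constants depending only on $n$:
\begin{enumerate}
\item $a>0$, $\tr a=1$ and $0<a:A\leq\eps$. For $M\in\Gamma$ we have $a:M\geq0$, and $a:M\geq a:A$ if also $\sigma_2(M)=\eps^2$.
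\item $a\geq cP_\nu$, $\tr A'>0$, and the quantities $N^2$, $\lambda^2a[\nu]$ and $\eps^2+|A'|^2$ are comparable.
\item If $a[e]\to0$ along a sequence of matrices $A$ and unit vectors $e$, then $a-P_e/m\to0$, and $\nu-e\to0$ for a suitable sign of $\nu$.
\end{enumerate}
\end{lem}
\begin{proof}
The first claim follows from $(\tr A)^2=|A|^2+2\eps^2$ and Cauchy-Schwarz. For the second, the eigenvalues of $A'$ are at most $\tr A/\sqrt2$, we have $\tr A/n\leq\lambda<\tr A$, and $(\tr A-\lambda)(\tr A+\lambda)=|A'|^2+2\eps^2$. For the third, $|A|\leq\tr A$ forces $A/\tr A-e\otimes e\to0$.
\end{proof}

Next we define solutions. A continuous function $u$ is a \emph{$2$-convex viscosity solution} to (\ref{Eq}) if the following hold at the point of contact. Every $C^2$ function $\varphi$ touching $u$ from above satisfies $D^2\varphi\in\Gamma$ and $\sigma_2(D^2\varphi)\geq f$. Every $C^2$ function $\varphi$ touching $u$ from below with $D^2\varphi\in\Gamma$ satisfies $\sigma_2(D^2\varphi)\leq f$.

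By a \emph{classical solution} we mean a smooth function with $D^2u\in\Gamma$ and $\sigma_2(D^2u)=\eps^2$ for some constant $\eps>0$. For these we use the notation above with $A=D^2u(x)$, and we set $L=a:D^2$. Then
$$Lu_i=0,\qquad 0<Lu\leq\eps,\qquad L|Du|^2=2N^2.$$
By \cite{CNS}, for any $\eps>0$ and any smooth boundary data on a ball there is a classical solution, smooth up to the boundary. If $u$ solves (\ref{Hom}), $w$ is classical, and $|u-w|\leq\delta$ on $\partial B_r$, then $w-\delta\leq u\leq w+\delta+\eps(r^2-|x|^2)$. So on closed balls, solutions to (\ref{Hom}) are uniform limits of classical solutions with $\eps\to0$. In particular they are subharmonic, and so are their restrictions to hyperplanes.

Third, we measure the failure of convexity in a ball $B$ of radius $R$ by
$$\Df_u(B)=\sup_{x,z\in B,\ 0\leq\theta\leq1}\big\{u((1-\theta)x+\theta z)-(1-\theta)u(x)-\theta u(z)\big\}+\eps R^2.$$
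The last term is included only for classical solutions. We also write
$$W_u(x,h)=u(x+h)-u(x)-Du(x)\cdot h.$$
We say that $(E_d)$ holds if all classical solutions in $B_R$ satisfy
\begin{equation}\tag{$E_d$}
\Df_u(B_r)\leq C(n,d)\,(r/R)^d\,\Df_u(B_R)\quad\text{for }0<r\leq R.
\end{equation}
Both theorems follow from:

\begin{prop}\label{Decay}
$(E_d)$ holds for every $d<2$.
\end{prop}

Finally, a relatively closed subset $\Sigma$ of an open set is called \emph{minimal} if, whenever the restriction to $\Sigma$ of a $C^2$ function $\varphi$ has a local maximum at $x$, there is a hyperplane $\Pi$ with $\tr_\Pi D^2\varphi(x)\leq0$. These are the $(m,0)$ sets of White \cite{W}. It is enough to test strict maxima, so the closure of a union of minimal sets is minimal. We will use the following fact about convex sets twice.

\begin{lem}\label{Convex}
If a nonempty closed convex set $S$ contains no hyperplane, then some quadratic polynomial with Hessian in the interior of $\Gamma$ has a strict local maximum on $S$.
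\end{lem}
\begin{proof}
Write $S=V\times S'$, where $V$ is a subspace with $\dim V\leq n-2$ and $S'\subset V^\perp$ contains no line. Some linear function $\ell$ on $V^\perp$ satisfies $\ell\leq C-|x|$ on $S'$. For small $\delta>0$ the function $\ell(x^\perp)+\delta|x^\perp|^2$ then has a local maximum $x_0$ on $S$. Subtract a small multiple of $|x-x_0|^2$.
\end{proof}

\section{A maximum principle along segments}\label{Segments}
For $z\in\R^n$ and a unit vector $e$ we consider the two functions
\begin{equation}\label{GDef}
G(x,t)=(1+t)\,u\!\left(\frac{x+tz}{1+t}\right)-u(x)-tu(z),\qquad G(x,t)=u(x+te)-u(x).
\end{equation}
Put $v=(z-x)/(1+t)$ in the first case and $v=e$ in the second.

\begin{lem}\label{MP}
Let $u$ be a classical solution. If $G-\Phi$ has a local maximum at a point where $t>0$ and $\Phi_{tt}<0$, then at this point
$$L\Phi+\eps\geq0\qquad\text{and}\qquad |\Phi_{tt}|\leq m|v|^2\left(L\Phi+\frac{a[D_x\Phi_t]}{|\Phi_{tt}|}+\eps\right).$$
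\end{lem}
\begin{proof}
We have $D^2G[(\xi,\tau)]=B[\xi+\tau v]-A[\xi]$ with $B\in\Gamma$. In particular $v\neq0$. Put $e=v/|v|$, $b=D_x\Phi_t/|v|$ and $l=|\Phi_{tt}|/|v|^2$. Then
$$B[\xi+se]\leq A[\xi]+D_x^2\Phi[\xi]+2s\,b\cdot\xi-ls^2$$
for all $\xi$ and $s$. Let $\xi$ have covariance $a$. Taking $s=0$ gives the first claim. Next take $s=-\xi\cdot e+s'$, with $s'$ independent of $\xi$ and of variance $1/m$. The covariance of $\xi+se$ is $(I-P_eAP_e/\tr A)/m$, so $\E B[\xi+se]\geq0$. Hence
$$0\leq\eps+L\Phi-2\,ab\cdot e-l\,a[e]-l/m\leq\eps+L\Phi+a[b]/l-l/m.\qedhere$$
\end{proof}

\begin{lem}\label{Holder}
Classical solutions satisfy
\begin{equation}\label{Support}
-W_u(x,h)\leq C\,\Df_u(B_{|h|}(x)),
\end{equation}
\begin{equation}\label{Theta}
u((1-\theta)x+\theta z)-(1-\theta)u(x)-\theta u(z)\leq C\theta\,\Df_u(B_{2|x-z|}(z)).
\end{equation}
Moreover $(E_{d_0})$ holds with $d_0=1/(32m)$.
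\end{lem}
\begin{proof}
We use the first function in (\ref{GDef}). Let $|z-x_0|=1$ and $\Df=\Df_u(B_1(x_0))$. On the boundary of $B_1(x_0)\times(0,1)$ we have
$$G\leq\Phi:=\Df\left(11m(2t-t^2)+2|x-x_0|^2\right).$$
At an interior maximum of $G-\Phi$, Lemma \ref{MP} would give $22m\Df\leq20m\Df$. So $G\leq\Phi$ throughout. Now $G_t=-W_u(x_t,z-x_t)$, where $x_t=(x+tz)/(1+t)$. Differentiating at $(x_0,0)$ and rescaling gives (\ref{Support}). Integrating (\ref{Support}) in $t$ gives (\ref{Theta}).

Now let $\Df=\Df_u(B_3(z))$ and $r=|x-z|\leq1$. Applying (\ref{Theta}) from both ends of the segment, we get $G\leq C_1\Df\min(t,1)$, and we may take $C_1\geq16m$. Let $\Phi=C_1\Df\,t^{1/2}r^{d_0}$ and $\delta>0$. If $G-\Phi-\delta t$ is somewhere positive, it has a maximum with $0<r<1$ and $t>0$. There Lemma \ref{MP} gives
$$\frac{(1+t)^2}{4mt^2}\,\frac{\Phi}{r^2}\leq(d_0+d_0^2)\frac{\Phi}{r^2}+\eps.$$
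Each of the two terms on the right is at most a quarter of the left side, a contradiction. Thus $G\leq\Phi$, which implies $(E_{d_0})$.
\end{proof}

Note that (\ref{Support}) contains the interior gradient estimate for (\ref{Hom}). The next two lemmas concern entire solutions to (\ref{Hom}), and use the second function in (\ref{GDef}). A positive interior maximum of $G-\Phi$ persists for classical approximations, so we may apply Lemma \ref{MP} with $\eps$ as small as we like.

\begin{lem}\label{Lipschitz}
Let $u$ be a globally Lipschitz solution to (\ref{Hom}) in $\R^n$. If $R_j\to\infty$ and $u(R_j\,\cdot)/R_j\to w$ locally uniformly, then $w$ is convex.
\end{lem}
\begin{proof}
We show that $w(e)=\operatorname{ess\,sup}Du\cdot e$ for all $e$. The inequality $\leq$ is clear. Suppose it is strict for some $e$. After rescaling and subtracting a linear function we have $|e|=1$, $\operatorname{ess\,sup}u_e=0$ and $w(e)<0$. Let $G$ correspond to $u(R_j\,\cdot)/R_j$. Then $G\leq0$ for $t\geq0$, and there is $\delta>0$ such that $G(\cdot,1)\leq-\delta$ in $B_{2\delta}$ for all large $j$.

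For $x_0\in B_\delta$ put $\varphi=t-|x-x_0|^2/\delta^2$ and $\Phi=-\delta e^{-K}(e^{K\varphi}-1)$, where $K=4m/\delta^2$. Then $G\leq\Phi$ on the boundary of $\{\varphi>0,\ t<1\}$. Inside,
$$L\Phi+a[D_x\Phi_t]/|\Phi_{tt}|=|\Phi_{tt}|/(2m),$$
so $G\leq\Phi$ there by Lemma \ref{MP}. Hence $u_e\leq-\delta Ke^{-K}$ a.e.\ in $B_{\delta R_j}$ for all large $j$, a contradiction.
\end{proof}

We say that $u$ has \emph{subquadratic growth} if there are $d\in(1,2)$ and $R_j\to\infty$ such that $|Du|\leq CR_j^{d-1}$ in $B_{R_j}$.

\begin{lem}\label{Plane}
If an entire solution to (\ref{Hom}) with subquadratic growth is affine on a hyperplane, then it is convex.
\end{lem}
\begin{proof}
We may assume that $u=0$ on $\{x_n=0\}$. Write $x=(x',x_n)$. Fix a unit vector $e\perp e_n$ and $\gamma\in(d-1,1)$. With $R=R_j/4$, the function $w=u(R\,\cdot)/(CR^d)$ is $1$-Lipschitz in $B_4$. Let $G$ correspond to $w$ and let $|x_0'|\leq1$. On the set
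$$\{|x'-x_0'|\leq1,\ 0\leq x_n\leq1,\ 0\leq t\leq1\}$$
we have $G\leq\min(t,2x_n)$. So for $K\geq2$, on the boundary of this set,
$$G\leq\Phi:=x_n^\gamma\chi,\qquad\chi:=K(2t-t^{3/2})+2|x'-x_0'|^2.$$
Suppose that $G-\Phi$ has a positive interior maximum, and put $b^2=a[e_n]/x_n^2$. Since $|D_x\chi|\leq C\chi^{1/2}$, we have $L\Phi\leq x_n^\gamma(C-cb^2\chi)$, with constants depending only on $\gamma$. The first inequality of Lemma \ref{MP} gives $Ktb^2\leq b^2\chi\leq C$. The second gives
$$Kt^{-1/2}\leq C(1+Kt^{1/2}b^2)\leq Ct^{-1/2},$$
which is false for $K=K(n,\gamma)$ large.

Thus $G\leq\Phi$, and by symmetry $|w_e|\leq2K|x_n|^\gamma$ in $B_1$. That is, $|u_e|\leq CR^{d-1-\gamma}|x_n|^\gamma$ in $B_R$. Letting $j\to\infty$ we see that $u$ depends only on $x_n$. It is subharmonic, hence convex.
\end{proof}

\section{Blow-up sequences}\label{BlowUp}
From here to the end of the proof of Proposition \ref{Decay}, we assume by way of contradiction that
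$$d:=\sup\{d':(E_{d'})\text{ holds}\}<2.$$
By Lemma \ref{Holder}, $d>0$. A \emph{blow-up sequence} is a sequence of classical solutions $u_j$ in balls $B_{T_j}$, with $T_j\to\infty$, such that
\begin{enumerate}
\item $\Df_{u_j}(B_R)\leq CR^d$ for $1\leq R\leq T_j$, with $C$ independent of $j$;
\item $u_j(0)=|Du_j(0)|=0$, and $u_j\leq-1$ at both ends of a segment in $B_2$ through the origin.
\end{enumerate}
Note that (1) forces $\eps_j\to0$.

Any sequence with (1) and $\Df_{u_j}(B_1)\to1$ can be \emph{normalized} to a blow-up sequence. Take a segment in $B_1$ on which $u_j$ exceeds its linear interpolant by at least $1/2$. Move the origin to the point of largest excess, subtract the tangent plane there, and multiply by two.

\begin{lem}\label{Exists}
There exists a blow-up sequence.
\end{lem}
\begin{proof}
If not, there is $T>1$ such that for every classical solution in $B_1$, the function $\phi(r)=r^{-d}\Df_u(B_r)$ satisfies $\phi(r)\leq\frac12\sup_{[r,Tr]}\phi$ for all $r\leq1/T$. Iterating gives $\phi(r)\leq Cr^\delta\phi(1)$ for some $\delta>0$. This contradicts the definition of $d$.
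\end{proof}

Let $u_j$ be any blow-up sequence and write $W_j=W_{u_j}$. Put
$$r=|x-z|,\qquad\rho=(1+|x|^2+|z|^2)^{1/2}.$$
By (\ref{Support}) and $(E_{d_1})$, for each $d_1\in(0,d)$ we have
\begin{equation}\label{Modulus}
-W_j(x,z-x)\leq Cr^{d_1}\rho^{d-d_1}\quad\text{whenever }3\rho\leq T_j.
\end{equation}
In particular $u_j(z)\geq-C|z|^{d_1}(1+|z|)^{d-d_1}$.

After passing to a subsequence, $u_j$ epi-converges to a lower semicontinuous function $u:\R^n\to(-\infty,\infty]$. This means that $\liminf u_j(x_j)\geq u(x)$ whenever $x_j\to x$, and that $u_j(x_j)\to u(x)$ for some such sequence. We call $u$ a \emph{blow-up limit}.

The set $\Omega=\{u<\infty\}$ is convex by (1). In its interior the $u_j$ are locally uniformly bounded, as one sees by applying (1) repeatedly in a simplex. By (\ref{Modulus}) so are their gradients. Hence in the interior of $\Omega$ the convergence is locally uniform, and $u$ is a locally Lipschitz solution to (\ref{Hom}).

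We have $u(0)=0$, and $u\leq-1$ at the ends of a segment through $0$. If $\Omega$ has an interior point, we can contract this segment slightly toward it. By (\ref{Theta}) and lower semicontinuity, $u$ is then \emph{not convex in the interior of $\Omega$}.

\begin{prop}\label{Finite}
Every blow-up limit is finite on all of $\R^n$.
\end{prop}
\begin{proof}
Suppose not. After a rotation, $\Omega\subset\{x_n\geq-b\}$ for some $b\geq0$. If $\Omega$ has no interior, we arrange that $b=0$ and $\Omega\subset\{x_n=0\}$. Fix $\gamma$ with $\max(0,d-1)<\gamma<\min(1,d)$. For $d_1<d$ close to $d$, put
$$\omega=d_1-\gamma,\qquad\eta=2(d-d_1),\qquad\text{so that }0<\omega<\omega+\eta<1.$$
We claim that for suitable $d_1$ and $K$ the following holds. If $(x_j,u_j(x_j),Du_j(x_j))\to(x,t,y)$ and $z\in\Omega$, then
\begin{equation}\label{Wall}
t+y\cdot(z-x)-u(z)\leq K\rho^\eta r^\omega\left((x_n+b)^\gamma+(z_n+b)^\gamma\right).
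\end{equation}

\smallskip
\noindent{\it Step 1: The maximum point.} Suppose that (\ref{Wall}) fails. For $\delta\in(0,1)$ let $H(x)=(x_n+b+\delta)_+$ and
$$\Phi(x,z)=K\rho^\eta\left(r^\omega H(x)^\gamma+r^\omega H(z)^\gamma+\delta r^{d_1}\right)=:\Phi^1+\Phi^2+\Phi^3.$$
Fix $\delta$ small. Then for small $\mu>0$ and large $j$, the function
$$-W_j(x,z-x)-\Phi(x,z)-\mu|Du_j(x)|^2$$
is positive somewhere in a fixed bounded set. By (\ref{Modulus}) it has a positive interior maximum in $\{\rho\leq R\}$, for some $R$ independent of $\mu$ and $j$.

At the maximum point, $|Du_j(x)|\leq C\mu^{-1/2}$. Hence $u_j(x)$ is bounded, by (\ref{Modulus}) with $z=0$, and $u_j(z)$ is bounded because $W_j<0$. It follows that $H(x),H(z)\geq\delta/2$ for large $j$. By (\ref{Modulus}) again,
$$H(x),H(z)\leq\tau r,\qquad\tau:=(C/K)^{1/\gamma}.$$
Put $\kappa=\Phi/r^2$ and $e=(z-x)/r$, so that $|e\cdot e_n|\leq\tau$. The number $\kappa$ is bounded above and below independently of $\mu$ and $j$. In the rest of the proof of (\ref{Wall}), $c$ and $C$ depend only on $n$ and $\gamma$. We write $o(1)$ for quantities that become small when we take first $K$ large, then $\mu$ small, and then $j$ large.

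Let $A,A',a,\nu,N$ refer to $D^2u_j(x)$, and let $\tilde a$ refer to $D^2u_j(z)$. Consider variations $(\xi,\zeta)$ of $(x,z)$ with covariances $\theta a$ and $\tilde a$, where $0\leq\theta\leq1$. The third derivatives of $u_j$ drop out because $L(Du_j)=0$. The second variation thus gives
\begin{equation}\label{Second}
2\,\E(A\xi\cdot\zeta)\leq\E\,D^2\Phi[(\xi,\zeta)]+2\eps_j+2\theta\mu N^2.
\end{equation}
Let $X=|\xi|+|\zeta|$, and define $Y\geq0$ by
$$\kappa Y^2=\Phi^1\xi_n^2/H(x)^2+\Phi^2\zeta_n^2/H(z)^2.$$
For $\tau\leq1$ we have $Y^2\geq\frac13\tau^{\gamma-2}(\xi_n^2+\zeta_n^2)$. Let $\Phi_r$ and $\Phi_{rr}$ be the derivatives in $r$ with $\rho$ and $H$ held fixed. Then
\begin{equation}\label{HessPhi}
\begin{split}
D^2\Phi[(\xi,\zeta)]\leq{}&\Phi_{rr}\,(e\cdot(\zeta-\xi))^2+\frac{\Phi_r}{r}|P_e(\zeta-\xi)|^2-\gamma(1-\gamma)\kappa Y^2\\
&+C\kappa\left(Y|\zeta-\xi|+\eta X(X+Y)\right).
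\end{split}
\end{equation}
In particular, the left side is at most $\kappa(CX^2-cY^2)$.

\smallskip
\noindent{\it Step 2: Both operators are nearly the horizontal Laplacian.} First we show that $N\leq C\kappa$. Suppose that $N>C_1\kappa$ with $C_1$ large. By Lemma \ref{Algebra}(2), the matrix $\sqrt a\,A$ has two singular values of size at least $cN$, and $\tilde a$ has at most one small eigenvalue. So $\tr(\sqrt a\,A\sqrt{\tilde a}\,O)\geq cN$ for some orthogonal matrix $O$. Let $g$ be a standard Gaussian vector, and take $\xi=(C_1\kappa/N)\sqrt a\,g$ and $\zeta=\sqrt{\tilde a}\,Og$. Then (\ref{Second}) gives $cC_1\kappa\leq(C+o(1))\kappa$, a contradiction.

Next take $\xi$ and $\zeta$ independent, with $\theta=1$. We obtain $\E Y^2\leq C$, so $a[e_n]+\tilde a[e_n]=o(1)$. By Lemma \ref{Algebra}(3), $\nu=e_n+o(1)$, and both $a$ and $\tilde a$ equal $P_{e_n}/m+o(1)$.

\smallskip
\noindent{\it Step 3: Translation and reflection.} Let $\tilde g=P_\nu g+g_0\nu$, where $g_0$ is a standard Gaussian variable independent of $g$. Take $\xi=\sqrt a\,g$ and $\zeta=\sqrt{\tilde a}\,O\tilde g$ with $O$ orthogonal. Since $|A'|\leq C\kappa$,
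$$\E(A\xi\cdot\zeta)=\tr(\sqrt a\,A'\sqrt{\tilde a}\,O)=\tfrac1m\tr(A'O)+o(1)\kappa.$$
If $O=I$, then $\E|\zeta-\xi|^2=o(1)$. As $\tr A'>0$, (\ref{Second}) and (\ref{HessPhi}) give
$$\E Y^2\leq C\eta+o(1).$$
The first variation in $x$ reads $A(z-x-2\mu Du_j)=D_x\Phi$. We apply $P_\nu$ and use $|P_\nu e_n|^2\leq Ca[e_n]$ to get
$$\left|A'[e]+\Phi_r/r\right|\leq C\kappa\left((\E Y^2)^{1/2}+\eta+o(1)\right).$$
Now let $O=I-2e\otimes e$. Then $\zeta-\xi=-2(\xi\cdot e)e+o(1)$ in mean square, $\tr(A'O)\geq-2A'[e]$, and $\E Y^2$ is unchanged. Hence (\ref{Second}) and (\ref{HessPhi}) give
$$\Phi_r/r-\Phi_{rr}\leq(C\sqrt\eta+o(1))\kappa.$$
The left side is at least $\min\{\omega(2-\omega),\,d_1(2-d_1)\}\kappa$. For $d_1$ close to $d$ and $K$ large this is a contradiction, which proves (\ref{Wall}).

\smallskip
\noindent{\it Step 4: Conclusion.} If $\Omega\subset\{x_n=0\}$ and $b=0$, then (\ref{Wall}) with $x_j=0$ gives $u\geq0$, which is false. So $\Omega$ has interior. Let $y=(y',y_n)$ be the gradient of $u$ at an interior point of differentiability. We claim that $y'=0$. Otherwise we may assume that $y'=ke_1$ with $k>0$.

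Let $H=z_n+b$ and $q=\omega+\eta<1$. The estimate (\ref{Wall}) applies at the chosen point, since $y$ is a limit of gradients of $u_j$, and it applies at the origin. Hence for large $R$,
$$u(z)\geq k(z_1)_+-CR^q(1+H)\quad\text{in }\{|z'|\leq R,\ 0\leq H\leq R\}.$$
Consider
$$\psi(w)=\frac{w_1+w_1^2}{2}-\frac{|w'|^2}{4m}+\frac1{8m}+C_2w_n^2.$$
Its Hessian is interior to $\Gamma$ when $C_2=C_2(n)$ is large. For large $R$, the function
$$u+2CR^qH-kR\,\psi(z'/R,H/R)$$
is negative at the origin, positive on the side and the top of the cylinder, and infinite below it. So it has a local minimum. Then so do the corresponding functions with $u_j$ in place of $u$, which contradicts $\eps_j\to0$.

Thus in the interior of $\Omega$ the function $u$ depends only on $x_n$. It is subharmonic, hence convex there, a contradiction.
\end{proof}

\section{Minimal sets}\label{MinimalSets}
In this section we assume that $d>1$ and fix $\beta\in(d-1,1)$. Let $u_j$ be a blow-up sequence that converges locally uniformly to $u$.

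By (\ref{Modulus}) with $d_1>1$, every limit $y$ of gradients $Du_j(x_j)$ with $x_j\to x$ satisfies, locally,
\begin{equation}\label{Subgradient}
u(z)\geq u(x)+y\cdot(z-x)-C|z-x|^{d_1}.
\end{equation}
Conversely, every Fr\'echet subgradient of $u$ is such a limit. So the subdifferential $\partial u(x)$ is nonempty, compact and convex, and has closed graph. It is a point or a segment. Indeed, otherwise a tangent function of $u$ at $x$, minus a linear function, would be touched from below by $x_1^2+x_2^2$ in suitable coordinates.

Let $J(x)$ be the length of $\partial u(x)$. The function $J$ is upper semicontinuous, and
\begin{equation}\label{Jump}
\limsup W_j(x_j,h_j)/|h_j|\leq J(x)\quad\text{if }x_j\to x,\ h_j\to0.
\end{equation}
Equality holds if $Du_j(x_j)$ tends to one end of $\partial u(x)$, and $h_j$ points toward the other end and tends to zero slowly.

For $K\geq1$ and $\Lambda>0$ we define
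$$F_j(x,h)=K\,\frac{W_j(x,h)}{|h|}-\Lambda\,\frac{|h|^{1+\beta}}{W_j(x,h)}$$
where $W_j>0$, and $F_j=-\infty$ elsewhere. The first term detects jumps of the gradient, and the second detects the failure of $C^{1,\beta}$ bounds.

\begin{lem}\label{Jacobi}
Let $K=K_j$, $\Lambda=\Lambda_j$ and $M=M_j\geq0$, with $M_j/K_j\to0$. Suppose that $F_j-\psi_j(x)-M_j|Du_j(x)|^2$ has a local maximum at $(x_j,h_j)$. Assume that $x_j$, $h_j$, $D\psi_j(x_j)$ and $L\psi_j(x_j)$ are bounded, and that $|h_j|^{1+\beta}/W_j(x_j,h_j)\to0$. Then at $x_j$, with $e=h_j/|h_j|$,
$$a-P_e/m\to0,\qquad\text{and}\qquad L\psi_j\geq0\ \text{ for large }j.$$
If in addition $K_j=1$, $M_j=0$ and $\Lambda_j|h_j|^{2+\beta}/W_j^2\to0$, then $a[D\psi_j]\to0$.
\end{lem}
\begin{proof}
We drop the index $j$, and put $r=|h|$ and $\phi=\psi+M|Du|^2$. Define $p(r,\phi)>0$ by $Kp-\Lambda r^\beta/p=\phi$, and let $\Phi=rp$. After adding a constant to $\psi$, the function $W-\Phi(|h|,\phi(x))$ has a local maximum equal to zero. Put
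$$s=\frac{\Lambda r^\beta}{Kp^2+\Lambda r^\beta}\in(0,1),\qquad X=1-\beta s+2\beta s^2\in[7/8,2],\qquad\kappa=\frac{\Phi_r}{r}.$$
Direct computation gives $p_\phi=(1-s)/K$, $rp_r=\beta sp$, $\kappa=(1+\beta s)p/r$, and
$$\Phi_{rr}=\frac pr\,\beta s\,(X+\beta(1-s)),\qquad\Phi_{r\phi}=Xp_\phi,\qquad\Phi_{\phi\phi}=\frac{2rs}{p}\,p_\phi^2.$$
Since $2\beta s^2(X+\beta(1-s))\leq X^2-(1-\beta)X$, we obtain
\begin{equation}\label{Structure}
0<\Phi_{rr}\leq2s\kappa,\qquad\kappa-\Phi_{rr}\geq c\kappa,\qquad\Phi_{rr}\Phi_{\phi\phi}\leq(1-c)\Phi_{r\phi}^2,
\end{equation}
with $c=c(\beta)>0$.

At the maximum point $p=W/r$ is bounded, $\kappa\to\infty$ and $r\leq C/\kappa$. Also, $p_\phi D\phi$ is the sum of a bounded vector and $A$ applied to a vector tending to zero. The same is true of $b:=\Phi_{r\phi}D\phi$. Therefore
\begin{equation}\label{LPhi}
L\Phi=rp_\phi(L\psi+2MN^2)+\Phi_{\phi\phi}\,a[D\phi]\leq\frac{C+o(1)N^2}{\kappa}.
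\end{equation}
Let $B=D^2u(x+h)$ and $S=\Phi_{rr}\,e\otimes e+\kappa P_e$. The first and second variations in $(x,h)$ give
\begin{gather}
Ae=\kappa e-p_\phi D\phi,\label{First}\\
B[\xi+k]-A[\xi]-2A\xi\cdot k-D^3u(\xi,\xi,h)\leq D_x^2\Phi[\xi]+2(b\cdot\xi)(k\cdot e)+S[k].\label{SecondW}
\end{gather}
Taking $\xi=0$ gives $B\leq\kappa I$, so $|B|\leq n\kappa$. From now on $\xi$ has covariance $a$, so that the third derivative term averages to zero.

First take $k=-A\xi/(2n\kappa)$. Using $a:B\geq a:A$ and (\ref{LPhi}), we find that
$$N^2/\kappa\leq CN+(C+o(1)N^2)/\kappa.$$
Hence $N\leq C\kappa$ and $L\Phi\leq o(\kappa)$.

Next take $k=-2(w\cdot\xi)w$ for a unit vector $w$. Then $\xi+k$ is a reflection of $\xi$, so $\E B[\xi+k]\geq a:A$ by Lemma \ref{Algebra}(1). Thus
\begin{equation}\label{Reflect}
\tfrac14L\Phi\geq aw\cdot Aw+(w\cdot e)\,ab\cdot w-a[w]\,S[w].
\end{equation}
With $w=e$ and (\ref{First}), this gives $(\kappa-\Phi_{rr})a[e]\leq o(\kappa)$. Hence $a[e]\to0$, so $a-P_e/m\to0$ and $\nu-e\to0$. Taking the product of (\ref{First}) with $\nu$ shows that $\lambda/\kappa\to1$. By Lemma \ref{Algebra}(2), $N^2$ is then comparable to $\kappa^2a[\nu]$. In particular $N=o(\kappa)$. We also have $|b|=o(\kappa)$.

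Finally, fix a small $\delta>0$, and take $w$ parallel to $\nu+q$, where
$$q=\frac{P_\nu b}{2(\Phi_{rr}+\delta\kappa)}\to0.$$
Then $S[w]=\Phi_{rr}+o(\kappa)$ and $|aq\cdot Aq|\leq o(\kappa)a[q]$. So (\ref{Reflect}) gives
$$L\Phi\geq c\,\frac{N^2}{\kappa}+(1-o(1))\frac{a[b]}{\Phi_{rr}+\delta\kappa}.$$
We compare this with the identity in (\ref{LPhi}). The term $2rp_\phi MN^2=o(1)N^2/\kappa$ is absorbed by the first term on the right. By (\ref{Structure}), for small $\delta$ the term $\Phi_{\phi\phi}a[D\phi]$ is absorbed by a fixed fraction of the second. For large $j$ we are left with
$$L\psi\geq\frac{c\,p_\phi}{(s+\delta)p}\,a[D\phi],$$
where $c$ is independent of $\delta$. This proves that $L\psi\geq0$. Under the additional hypotheses, $s\to0$, $p_\phi\to1$ and $\phi=\psi$. The last claim follows because $\delta$ is arbitrary.
\end{proof}

\begin{lem}\label{Level}
For every $c>0$ the set $\{J\geq c\}$ is minimal.
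\end{lem}
\begin{proof}
Suppose first that $J-\psi$ has a local maximum at $x$, with $J(x)>0$ and $\psi\in C^2$. We may take the maximum to be strict. Choose $(x_j',h_j')$ giving equality in (\ref{Jump}), and let $K_j=1$ and $\Lambda_j=|h_j'|^{-\beta/2}$. By (\ref{Jump}), $F_j-\psi$ has local maxima $(x_j,h_j)\to(x,0)$ at which $W_j/|h_j|\to J(x)$ and $\Lambda_j|h_j|^\beta\to0$. Lemma \ref{Jacobi} gives a hyperplane $\Pi$ with
\begin{equation}\label{Geometric}
\tr_\Pi D^2\psi(x)\geq0\qquad\text{and}\qquad D\psi(x)\perp\Pi.
\end{equation}

Now let $\varphi$ have a strict local maximum on $\{J\geq c\}$ at $x_0$. Put $\chi(t)=\delta t-\delta^{-1}(c-t)_+^3$. As $\delta\to0$, the function $\chi(J)+\varphi$ has local maxima $x_\delta\to x_0$ with $J(x_\delta)>0$. Apply (\ref{Geometric}) to $\psi=\chi^{-1}(\mathrm{const}-\varphi)$. The term involving $\chi''$ vanishes on $\Pi$, so $\tr_\Pi D^2\varphi(x_\delta)\leq0$. Let $\delta\to0$.
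\end{proof}

\begin{lem}\label{Leaf}
Let $c\geq0$, and suppose that $J\leq c$ in an open set $\mathcal O$. Suppose that $x_j\to x_0\in\mathcal O$, $h_j\to0$, $Du_j(x_j)\to y_0$, and that $W_j(x_j,h_j)>0$ with
$$W_j(x_j,h_j)/|h_j|\to c,\qquad|h_j|^{1+\beta}/W_j(x_j,h_j)\to0.$$
Then there is a minimal set $\Sigma\subset\mathcal O$ containing $x_0$, on which
$$J=c,\qquad y_0\in\partial u,\qquad u(x)=u(x_0)+y_0\cdot(x-x_0).$$
\end{lem}
\begin{proof}
Subtracting tangent planes, we may assume that $u_j$ and $Du_j$ vanish at $x_j$. Choose $\Lambda_j\to\infty$ with $\Lambda_j|h_j|^{1+\beta}/W_j(x_j,h_j)\to0$. For each fixed $K$, (\ref{Jump}) shows that
$$\limsup_{j\to\infty}\ \sup\,(F_j-Kc)\leq0$$
on compact subsets of $\mathcal O\times\overline{B_1}$. This remains true with $K=K_j\to\infty$ slowly enough. We also arrange that $F_j(x_j,h_j)-K_jc$, $K_j/\Lambda_j$ and $K_j\eps_j$ tend to zero. Let $M_j=K_j^{1/2}$, and define
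$$F(x)=\limsup_{j\to\infty,\ z\to x}\ \sup_{|h|\leq1}\left\{F_j(z,h)-K_jc-M_j|Du_j(z)|^2-M_j^{1/2}u_j(z)^2\right\}.$$
Then $F$ is upper semicontinuous, $F\leq0$ and $F(x_0)=0$. Along any convergent sequence on which the expression in braces is bounded below, we have
$$M_j|Du_j|^2+M_j^{1/2}u_j^2\leq C,\qquad|h|^{1+\beta}/W_j\to0,\qquad W_j/|h|\geq c-o(1).$$
Let $\Sigma$ be the closure of $\{F>-\infty\}$ in $\mathcal O$. Then $u=0$, $0\in\partial u$ and $J=c$ on $\Sigma$.

Let $\varphi$ have a strict local maximum on $\Sigma$ at $x$. For small $\delta>0$, the function $F+\varphi/\delta$ has a finite local maximum at a point $x_\delta$, and $x_\delta\to x$ as $\delta\to0$. We make this maximum strict by a quartic perturbation. Lemma \ref{Jacobi} then applies along a subsequence, at points tending to $x_\delta$, with $\psi_j=M_j^{1/2}u_j^2-\varphi/\delta$. At these points $D(M_j^{1/2}u_j^2)\to0$ and
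$$L(M_j^{1/2}u_j^2)=2M_j^{1/2}\left(a[Du_j]+u_jLu_j\right)\to0.$$
We conclude that $\tr_\Pi D^2\varphi(x_\delta)\leq0$ for some hyperplane $\Pi$. Hence $\Sigma$ is minimal.
\end{proof}

\begin{lem}\label{Edge}
If $J\not\equiv0$, then $u$ is affine on a hyperplane.
\end{lem}
\begin{proof}
Choose coordinates so that $\partial u(0)=[y_-,y_+]$, with $y_+-y_-=ce_n$ and $c>0$. At points of $\{J\geq c\}$ near $0$, the segment $\partial u$ is close to $[y_-,y_+]$. Applying (\ref{Subgradient}) at two such points $x$ and $z$, with opposite ends of the two segments, gives
$$|x_n-z_n|\leq\delta_0|x'-z'|,\qquad\delta_0:=1/(2n).$$
This holds in a small cylinder $\mathcal O=B'_\rho\times(-\rho,\rho)$.

We claim that any nonempty minimal subset $\Sigma$ of $\mathcal O$ contained in $\{J\geq c\}$ projects onto all of $B'_\rho$. Otherwise a ball in the complement of the projection touches it at some $z'\in B_\rho'$, with $z\in\Sigma$. In suitable coordinates centered at $z$, we have $x_1\leq C|x'|^2$ and $|x_n|\leq\delta_0|x'|$ on $\Sigma$. For small $\mu>0$, the function
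$$\mu x_1+x_1^2+x_n^2-2\delta_0^2|x'|^2$$
then has a local maximum on $\Sigma$ at $z$. Its Hessian has positive trace on every hyperplane, a contradiction.

It follows that every such $\Sigma$ equals $\{J\geq c\}\cap\mathcal O$, and in particular contains $0$. By Lemma \ref{Level}, the sets $\{J\geq c'\}$ with $c'>c$ do not meet $\mathcal O$. That is, $J\leq c$ in $\mathcal O$.

Now apply Lemma \ref{Leaf} with $y_0=y_+$ and with $y_0=y_-$. On the graph $\{J=c\}\cap\mathcal O$ we find that $\partial u=[y_-,y_+]$ and $u=u(0)+y_\pm\cdot x$. Hence this graph is $\{x_n=0\}\cap\mathcal O$.

The set of points of $\{x_n=0\}$ at which $[y_-,y_+]\subset\partial u$ is closed. The argument just given applies at each of its points, and shows that it is also open. So it is the whole hyperplane, on which $u$ is therefore affine.
\end{proof}

The last lemma holds for any entire solution to (\ref{Hom}).

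\begin{lem}\label{Hull}
Let $u$ be an entire solution to (\ref{Hom}) with subquadratic growth. If $u$ is affine on a nonempty minimal subset of $\R^n$, then it is affine on a hyperplane.
\end{lem}
\begin{proof}
We first show that if $u\leq0$ on a minimal set $\Sigma$, then $u\leq0$ on every segment with ends in $\Sigma$. Let $d$ and $R_j$ be as in the definition of subquadratic growth. Fix $q\in(d,2)$, and let $R=R_j/4$ be large. Let $w$ be a mollification of $u$, lowered slightly so that $w\leq u$ in $B_{3R}$. Then $D^2w\in\Gamma$.

For $z_0,z_1\in\Sigma$ and $\theta\in[0,1]$, put $x=(1-\theta)z_0+\theta z_1$ and $z_1-z_0=re$ with $|e|=1$. Consider
$$Z=w(x)-C_1R^{d-2}|x|^2-KR^{d-q}\,\theta(1-\theta)r^q\quad\text{on }\{|x|\leq R,\ r\leq R\}.$$
For $C_1$ and $K$ large and independent of $R$, the gradient bound gives $Z\leq0$ where $|x|=R$, $r\in\{0,R\}$ or $\theta\in\{0,1\}$. Suppose that $Z$ has a positive maximum. Let $y$ and $A$ be the gradient and Hessian of $w-C_1R^{d-2}|x|^2$ at the corresponding point $x$. Put $\kappa=qKR^{d-q}r^{q-2}\geq KR^{d-2}$.

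The derivatives of $Z$ in $z_0$ and $z_1$ are positive multiples of
$$n_0=y+\theta\kappa re,\qquad n_1=y-(1-\theta)\kappa re.$$
Both vectors are nonzero, because $Z_\theta=0$ gives $y\cdot e=(1-2\theta)\kappa r/q$ and $q>1$. Let $\xi_i\perp n_i$ be unit vectors, let $t\in\R$, and put $X=(1-\theta)\xi_0+\theta\xi_1+te$. Using $\xi_i\perp n_i$ to eliminate $y$, we compute
\begin{equation}\label{Chord}
\begin{split}
D^2Z[(\xi_0,\xi_1,t/r)]={}&A[X]+\kappa\left(|X|^2-1+(2/q-1)t^2\right)\\
&+\kappa(2-q)\theta(1-\theta)((\xi_1-\xi_0)\cdot e)^2.
\end{split}
\end{equation}

We will use minimality in the following form. If $g\geq0$ on $\Sigma$ near $z\in\Sigma$, with $g(z)=0$ and $Dg(z)\neq0$, then $D^2g(z)$ has nonnegative trace on $Dg(z)^\perp$. To see this, test with $-g+Tg^2$ and let $T\to\infty$. The theorem on sums \cite[Theorem 3.2]{CIL}, applied to the zero function on each factor of $\Sigma\times\Sigma\times\R$, now shows that the sum of (\ref{Chord}) over orthonormal bases of $n_0^\perp$ and $n_1^\perp$ is nonpositive, for any choice of the numbers $t$.

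Let $e,e'$ be an orthonormal pair whose span contains $n_0$ and $n_1$. Use a common basis of $\{e,e'\}^\perp$, with $t=0$. The last pair $\xi_0,\xi_1$ lies in the span of $e$ and $e'$. For this pair we average over the two values of $t$ that give $X=be'\pm e$, where $|b|\leq1$. The mean of $t^2$ is at least one, so we obtain
$$(1-b^2)\tr_{(e')^\perp}A+b^2\tr A+\kappa(2/q-1)\leq0.$$
The first two terms sum to at least $-2nC_1R^{d-2}$. For large $K$ this is a contradiction. Hence $Z\leq0$. Letting $w\to u$ and then $R\to\infty$ proves the assertion.

Now subtract an affine function so that $u=0$ on the given minimal set, and let $x_0$ be a point of that set. Let $\Sigma^*$ be the closure of the union of all minimal sets contained in $\{u\leq0\}$. It is minimal. For $z\in\Sigma^*$ and $0<\theta<1$, the set $(1-\theta)z+\theta\Sigma^*$ is minimal, and it lies in $\{u\leq0\}$ by the first part. So $\Sigma^*$ is convex. By Lemma \ref{Convex} it contains a hyperplane, and hence the parallel hyperplane through $x_0$. There $u$ is subharmonic and nonpositive, and vanishes at $x_0$. So it vanishes identically.
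\end{proof}

\section{Proof of Theorem \ref{Main}}\label{ProofMain}

\begin{proof}[{\bf Proof of Proposition \ref{Decay}:}]
Assume that $d<2$, as in Section \ref{BlowUp}. By Lemma \ref{Exists} there is a blow-up limit. By Proposition \ref{Finite}, any blow-up limit $u$ is a nonconvex entire solution to (\ref{Hom}), and $\Df_u(B_R)\leq CR^d$ for $R\geq1$.

Choose $R_j\geq j$ at which $R^{-d}\Df_u(B_R)$ is at least half of its supremum over $R\geq j$. With $\Df_j=\Df_u(B_{R_j})$, we have $\Df_u(B_{RR_j})\leq2R^d\Df_j$ for all $R\geq1$. Let $v_j$ be classical solutions in $B_j$ that differ from $u(R_j\,\cdot)/\Df_j$ by $o(R_j^{-d})$, with $\eps_j\leq j^{-3}$. After normalization they form a blow-up sequence. By Proposition \ref{Finite}, a subsequence of it converges locally uniformly to a nonconvex entire solution $v$.

The gradient estimate then gives, along this subsequence,
\begin{equation}\label{Growth}
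\osc_{B_{R_j}}Du\leq C\Df_j/R_j\leq CR_j^{d-1}.
\end{equation}

Suppose that $d\leq1$. By (\ref{Growth}), $u$ is globally Lipschitz. It is not affine, so (\ref{Growth}) also gives $\Df_j\geq cR_j$. Then no limit of $u(R_j\,\cdot)/R_j$ is convex, contradicting Lemma \ref{Lipschitz}.

Hence $1<d<2$. By (\ref{Growth}), every blow-up limit has subquadratic growth, and in particular $v$ does. We claim that $v$ is affine on a hyperplane. Apply Section \ref{MinimalSets} to the normalized sequence $v_j\to v$. If $J\not\equiv0$, the claim is Lemma \ref{Edge}.

Suppose that $J\equiv0$. Since $u$ is subharmonic and not affine, it has a positive second difference. After rescaling, this yields bounded points $x_j$ and vectors $h_j$ with $|h_j|=c/R_j$, such that
$$W_{v_j}(x_j,h_j)\geq c'/\Df_j\geq c''|h_j|^d.$$
As $1+\beta>d$, Lemma \ref{Leaf} applies along a subsequence with $\mathcal O=\R^n$ and $c=0$. So $v$ is affine on a nonempty minimal set, and the claim follows from Lemma \ref{Hull}.

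Lemma \ref{Plane} now shows that $v$ is convex, a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Main}:}]
All balls below are centered at a point of $B_{1/2}$ and have radius at most $1/4$. Let $w$ be a classical solution in $B_r$ with $|w-u|\leq\delta$ on $\partial B_r$. Since $u$ is $2$-convex, $u\leq w+\delta+\eps r^2$.

For the opposite bound, take a smooth function $\tilde f>f$. Let $\psi$ be the smooth convex solution to $\det D^2\psi=\tilde f^{n/2}$ in $B_r$ with zero boundary values \cite{CNS}. Then $\sigma_2(D^2(w+\psi))\geq\sigma_2(D^2\psi)>f$, so $w+\psi-\delta\leq u$. Alexandrov's estimate and H\"older's inequality give
$$|\psi|\leq Cr\|\tilde f^{1/2}\|_{L^n(B_r)}\leq Cr^{1+\alpha}\|\tilde f\|_{L^p(B_r)}^{1/2}.$$
Fix $d\in(1+\alpha,2)$ and apply Proposition \ref{Decay} to $w$. Letting $\eps,\delta\to0$ and $\tilde f\to f$, we obtain
$$\Df_u(B_{\theta r})\leq C\theta^d\,\Df_u(B_r)+Cr^{1+\alpha}\|f\|_{L^p(B_1)}^{1/2},\qquad0<\theta<1.$$
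Choose $\theta$ with $C\theta^d\leq\theta^{1+\alpha}/2$ and iterate. This gives
$$\Df_u(B_r)\leq Cr^{1+\alpha}\left(\Df_u(B_{1/4})+\|f\|_{L^p(B_1)}^{1/2}\right).$$
Since $\Df_u(B)\leq2\|u-U\|_{L^\infty(B)}$ for every ball $B$ and every convex $U$, the theorem follows.
\end{proof}

\begin{rem}
Suppose only that $D^2u+KI\in\Gamma$ and $D^2u-KI\notin\operatorname{int}\Gamma$ in the viscosity sense. Then $|u-w|\leq\delta+C(K+\eps)r^2$ in the proof above. So the conclusion of Theorem \ref{Main} holds for every $\alpha<1$, with $K$ in place of $\|f\|_{L^p}^{1/2}$. This covers the admissible Lipschitz solutions to
$$\sigma_2(D^2u+B(x,u,Du))=f(x,u,Du)$$
with $B$ and $f\geq0$ continuous. An example is the $\sigma_2$-Loewner-Nirenberg problem in Euclidean domains, whose solutions need not be differentiable \cite{LN}.
\end{rem}

\section{Proof of Theorem \ref{Bernstein}}\label{ProofBernstein}

\begin{proof}[{\bf Proof of Theorem \ref{Bernstein}:}]
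Fix $\alpha\in(0,1)$ with $1+\alpha>d$. Theorem \ref{Main}, rescaled to $B_R$, gives
$$u(x+h)+u(x-h)-2u(x)\geq-CR^{d-1-\alpha}|h|^{1+\alpha}$$
for large $R$. Letting $R\to\infty$ shows that $u$ is convex.

Subtract a supporting affine function, so that $u\geq0$ and $S=\{u=0\}$ is nonempty. If $S$ contains no hyperplane, let $\varphi$ be the polynomial from Lemma \ref{Convex}. For small $\delta>0$ the function $u-\delta\varphi$ has a local minimum, which contradicts (\ref{Hom}). So $S$ contains a hyperplane. A convex function that is constant on a hyperplane is constant on every parallel hyperplane, and the theorem follows.
\end{proof}

\end{document}
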